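\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\U}{{\mathcal U}}
\newcommand{\LB}{{\mathcal L}}
\newcommand{\so}{{\mathfrak{so}}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\SheafHom}{{\mathcal H}om}
\newcommand{\SheafEnd}{{\mathcal E}nd}

\begin{document}
\title[Monodromy invariant classes and vector bundles]
{Monodromy invariant classes as characteristic classes of vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

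\begin{abstract}
Let $X$ be a compact K\"{a}hler manifold of $K3^{[n]}$-type, $n\geq 2$, which need not be projective. Markman realized a particular sequence of classes on $X\times X$, invariant under a subgroup of index at most $2$ of the monodromy group, as the characteristic classes of a twisted sheaf with singularities along the diagonal. We prove that \emph{every} class invariant under this subgroup, on \emph{every} power of $X$, is a rational combination of Chern characters of \emph{untwisted holomorphic vector bundles}. This applies to the following classes.
\begin{enumerate}
\item
The Beauville-Bogomolov class on $X\times X$, and each K\"{u}nneth component of the diagonal and of Markman's classes.
\item
All Hodge classes on a very general $X$, if $n\leq 275$.
\end{enumerate}
The main tool is a generic vanishing theorem for hyperholomorphic bundles.
\end{abstract}
\maketitle
\tableofcontents

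\section{Introduction}
\subsection{The main results}
A compact K\"{a}hler manifold $X$ is of {\em $K3^{[n]}$-type} if it can be deformed to the Hilbert scheme $S^{[n]}$ of $n$ points on a $K3$ surface $S$. We assume throughout that $n\geq 2$. Such a manifold is simply connected and holomorphic symplectic of dimension $2n$, and the Beauville-Bogomolov pairing $q$ makes $H^2(X,\ZZ)$ a lattice of rank $23$. A very general $X$ has neither non-trivial line bundles nor proper subvarieties of positive dimension \cite{V-trianalytic}, but its powers carry many Hodge classes.

\begin{defi}
Let $Y$ be a compact K\"{a}hler manifold. A class in $H^*(Y,\QQ)$ is {\em analytic} if it is a polynomial with rational coefficients in Chern classes of coherent sheaves. It is a {\em vector bundle class} if it has the form
\[
\frac{1}{N}\left(ch(W_+)-ch(W_-)\right),
\]
for a positive integer $N$ and untwisted holomorphic vector bundles $W_+$ and $W_-$.
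\end{defi}

The two notions agree on projective manifolds. In general the second is more restrictive. Voisin showed that the class of a point on a very general complex torus of dimension at least $3$ is not a vector bundle class, and that Hodge classes on tori need not even be analytic \cite{voisin}.

Let $Mon(X)$ be the group of automorphisms of $H^*(X,\ZZ)$ obtained by parallel transport along loops in families of manifolds of $K3^{[n]}$-type. It acts on the discriminant group of $H^2(X,\ZZ)$ through a character $\rho:Mon(X)\rightarrow\{\pm 1\}$, which is trivial for $n=2$ \cite[Sec. 1.1]{M}.

\begin{defi}
A class in $H^*(X^d,\QQ)$ is {\em invariant} if it is fixed by the diagonal action of $\ker(\rho)$.
\end{defi}

Invariant classes are sums of Hodge classes, and they remain so under every deformation of $X$ \cite[Lemma 3.2]{M}. Markman defined invariant classes $\kappa_i(X\times X)$ in $H^{2i}(X\times X,\QQ)$, up to sign when $i$ is odd. He proved that for $2\leq i\leq 2n-1$ they are the characteristic classes of a twisted reflexive sheaf of rank $2n-2$, which is singular along the diagonal \cite[Theorem 1.4]{M}. These classes are therefore analytic. We extend this conclusion to all invariant classes on all powers of $X$, and we remove both the twist and the singularities.

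\begin{thm}
\label{thm-main}
Let $X$ be a manifold of $K3^{[n]}$-type, $n\geq 2$, and let $d\geq 1$. Every invariant class in $H^*(X^d,\QQ)$ is a vector bundle class. Furthermore, if $\omega$ is a K\"{a}hler class on $X$ which is not orthogonal to any non-zero class in $H^{1,1}(X,\ZZ)$, then the bundles $W_\pm$ can be chosen to be hyperholomorphic with respect to $\omega$.
\end{thm}

The theorem is proved in Section \ref{sec-proof}. The proof gives no control of the ranks of $W_\pm$. Since the K\"{u}nneth components of an invariant class are invariant, we obtain the following.

\begin{cor}
For every $X$ of $K3^{[n]}$-type the following are vector bundle classes on $X\times X$.
\begin{enumerate}
\item The Beauville-Bogomolov class $q^{-1}\in H^2(X,\QQ)\otimes H^2(X,\QQ)$.
\item The classes $\kappa_i(X\times X)$, for all $i$, and each of their K\"{u}nneth components.
\item The class of the diagonal and each of its K\"{u}nneth components.
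\end{enumerate}
\end{cor}

The main difficulty is that direct images of vector bundles need not be locally free. So it is not clear that vector bundle classes can be composed as correspondences. We show that they can, for hyperholomorphic bundles on products of very general manifolds of $K3^{[n]}$-type (Theorem \ref{thm-gysin}). The reason is a generic vanishing theorem. After tensoring with a general member of a family of bundles built from a Fourier-Mukai kernel, a hyperholomorphic bundle has cohomology only in the middle degree. We next show that all invariant classes are obtained by such correspondences from a single class $u(v)$ in $H^*(X,\QQ)$ (Propositions \ref{prop-generators} and \ref{prop-lefschetz}). Finally, we realize $2u(v)$ by a twisted vector bundle $G$ of rank $4n-4$ on $X$ (Proposition \ref{prop-G}). The image of $q^{-1}$ in $H^4(X,\QQ)$ is then equal to $c_2(TX)+\kappa_2(G)$.

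Theorem \ref{thm-main} accounts for all Hodge classes in a large range. Let $T$ be the orthogonal complement of $H^{1,1}(X,\QQ)$ in $H^2(X,\QQ)$ and set $t:=\dim T$.

\begin{cor}
\label{cor-hodge}
Assume that $T$ is non-degenerate and that its Hodge group is $SO(T)$. Then every Hodge class in $H^{2k}(X^d,\QQ)$ is analytic, provided that
\begin{equation}
\label{eq-range}
\min\{k,\,2nd-k\} \ < \ \sum_{j=1}^t\lceil j/d\rceil.
\end{equation}
If, in addition, $t=23$, then every such class is a vector bundle class. In particular, all Hodge classes on a very general manifold of $K3^{[n]}$-type are vector bundle classes, for $n\leq 275$.
\end{cor}

The corollary is proved in Section \ref{sec-hodge}. One would like to drop the condition (\ref{eq-range}), and we have not been able to do so. For very general $X$ the problem reduces to one class, the generator of $\wedge^{23}H^2(X,\QQ)\subset H^{46}(X^{23},\QQ)$, which is of Hodge type but is not invariant (Remark \ref{rem-det}). We do not know whether it is analytic.

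The sheaf of \cite{M} was later shown to remain rigid along twistor deformations \cite{MMV}, and to be stable with respect to every K\"{a}hler class on $X$ \cite{M-naturality}. For projective $X$ its characteristic classes were used by Charles and Markman to prove the standard conjectures \cite{CM}, and by Floccari and Fu to study the motive of $X$ \cite{FF}. We do not claim the projective case of the above statements as new. See also \cite{OpenAI} for products of projective $K3$ surfaces.

The work closest to ours is \cite{M-isometries}, where Markman constructs twisted locally free Fourier-Mukai kernels over products $X\times Z$ and uses them to express the dual Lefschetz operators. We rely on both results. When $X$ is very general, $Z$ is not isomorphic to $X$, and composing two such kernels yields a priori only a complex of twisted coherent sheaves on $X\times X$. Our vanishing theorem combines the deformation argument of Green and Lazarsfeld \cite{GL} with Verbitsky's Lefschetz theorem for hyperholomorphic bundles \cite{V-bundles}. The integral transform used to construct $G$ was studied by Addington \cite{addington} and by Markman and Mehrotra \cite{MM}. For other constructions of stable hyperholomorphic bundles from sheaves on $K3$ surfaces see \cite{ogrady}.

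\subsection{Notation}
\label{sec-notation}
Sheaves are untwisted unless stated otherwise. We refer to \cite[Sec. 2.2 and 6.1]{M} for twisted sheaves and their slope-stability. If $W$ is a twisted perfect complex of rank $r>0$, then $\kappa(W)$ is the $r$-th root, with constant term $r$, of $ch(W^{\otimes r}\otimes\det(W)^{-1})$. The summand of degree $2i$ of a class $\alpha$ is $\alpha_i$, and $\alpha^\vee:=\sum(-1)^i\alpha_i$. The projection of a product onto its $j$-th factor is $\pi_j$.

Let $X$ be of $K3^{[n]}$-type and set $V:=H^2(X,\QQ)$. We denote by $\{x_a\}$ and $\{x^a\}$ a pair of $q$-dual bases of $V$. The Riemann-Roch formula $\int_X\exp(x)td_X=\binom{q(x,x)/2+n+1}{n}$ of \cite{EGL} shows that a rational multiple $\tau_X$ of $(td_X)_{2n-2}$ satisfies
\begin{equation}
\label{eq-tau}
\int_X xy\,\tau_X=q(x,y),\qquad x,y\in V.
\end{equation}

Let $L_x$ be cup product with $x\in V$. If $q(x,x)\neq 0$, let $\Lambda_x$ be $q(x,x)$ times the dual Lefschetz operator of $x$. The map $x\mapsto\Lambda_x$ extends linearly to $V$. These operators generate the Lie algebra
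\begin{equation}
\label{eq-LLV}
{\mathfrak g}=\Lambda_V\oplus\so(V)\oplus\QQ h\oplus L_V,
\end{equation}
where $h$ is the grading operator \cite{LL}. The summand $\so(V)$ is the Lie algebra of the Zariski closure of $Mon(X)$, and its complexification contains the operator defining the Hodge decomposition (see the proof of \cite[Lemma 3.2]{M}).

\section{Hyperholomorphic vector bundles}
We collect the facts we need from Verbitsky's theory. Subsection \ref{sec-twistor} treats deformations, and Subsection \ref{sec-cohomology} treats cohomology.

\subsection{Twistor deformations}
\label{sec-twistor}
By a {\em hyperk\"{a}hler manifold} we mean a compact manifold $Y$ with a chosen hyperk\"{a}hler structure $(g,I,J,K)$. It is regarded as a complex manifold via $I$, with holomorphic symplectic form $\sigma$. The group $Sp(1)$ of unit quaternions acts on differential forms and permutes transitively the induced complex structures $I_s$, $s\in\PP^1$. Products are given the product structure.

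A {\em hyperholomorphic bundle} is a vector bundle with a unitary connection whose curvature has type $(1,1)$ for every $I_s$. Equivalently, the curvature is $Sp(1)$-invariant. A twisted vector bundle $W$ of rank $r$ is {\em projectively hyperholomorphic} if its projective bundle has a compatible $PU(r)$-connection with this property. In that case we represent $W$ by local $SU(r)$-bundles with connection, glued by parallel isomorphisms whose cocycle takes values in the group $\mu_r$ of $r$-th roots of unity.

We use the following results of \cite[Theorems 2.3, 2.5, and 11.1]{V-bundles}. A hyperholomorphic bundle is a direct sum of slope-stable hyperholomorphic bundles. Conversely, let $W$ be a slope-stable twisted vector bundle such that $\kappa_2(W)$ has type $(2,2)$ for all $I_s$. Then $W$ is projectively hyperholomorphic, and it is slope-stable for every $I_s$. If $W$ is untwisted and $c_1(W)=0$, then it is hyperholomorphic. In the twisted case the required Hermite-Einstein connection is provided by \cite{AB}. See also \cite[Sec. 6]{M}.

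\begin{defi}
Given a hyperk\"{a}hler manifold $Y$, let $A(Y)\subset H^*(Y,\QQ)$ be the $\QQ$-span of the Chern characters of untwisted hyperholomorphic bundles.
\end{defi}

\begin{lem}
\label{lem-A}
$A(Y)$ is a graded subring. It contains the Chern classes of $Y$, and it contains $\kappa(W)$ for every projectively hyperholomorphic $W$. These rings are preserved under pullback by projections and by diagonal embeddings.
\end{lem}

\begin{proof}
The tangent bundle is hyperholomorphic. So are tensor products, exterior powers, and the indicated pullbacks of hyperholomorphic bundles. The $k$-th Adams operation is a polynomial in exterior powers and multiplies $ch_i$ by $k^i$, so $A(Y)$ is graded. If $W$ is projectively hyperholomorphic of rank $r$, then $W^{\otimes r}$ is untwisted and hyperholomorphic, and $\kappa(W)$ is a polynomial in $ch(W^{\otimes r})$.
\end{proof}

\begin{lem}
\label{lem-deform}
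Let $X$ and $X'$ be of $K3^{[n]}$-type, with K\"{a}hler classes $\omega$ and $\omega'$. Assume that $\omega'$ is not orthogonal to any non-zero class in $H^{1,1}(X',\ZZ)$. Let $W$ be a twisted vector bundle on $X^d$ which is slope-stable with respect to $\sum\pi_j^*\omega$, and such that $\kappa_2(W)$ remains of Hodge type under all deformations of $X$. Then $W$ deforms to a projectively hyperholomorphic bundle on $(X',\omega')^d$, along a chain of twistor lines which does not depend on $W$. If $W$ is untwisted and $c_1(W)=0$, then the resulting bundle is untwisted and hyperholomorphic.
\end{lem}

\begin{proof}
Deform $W$ to a very general point $X_1$ of the twistor line of $\omega$. Every integral $(1,1)$-class on $X_1^d$ has degree zero. Hence the deformed bundle, being stable, has no subsheaf of intermediate rank, and so it is stable for every K\"{a}hler class. A very general point $X_2$ of the twistor line of $\omega'$ has trivial Picard group. There is a chain of twistor lines from $X_1$ to $X_2$ whose nodes have trivial Picard group \cite[Sec. 6.3]{M}. At each node, and at $X_2$, the deformed bundle is again stable for every K\"{a}hler class. So it extends along the next line.
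\end{proof}

\subsection{Cohomology and direct images}
\label{sec-cohomology}
The next lemma is due to Verbitsky \cite[Sec. 4 and 8]{V-bundles}. We recall the proof, since we need the form of the isomorphisms.

\begin{lem}
\label{lem-lefschetz}
Let $W$ be a hyperholomorphic bundle on a hyperk\"{a}hler manifold $Y$ of complex dimension $2n$.
\begin{enumerate}
\item
\label{item-rotation}
An element of $Sp(1)$ carrying $I$ to $I_s$ maps the harmonic $W$-valued $(0,i)$-forms for $I$ isomorphically onto those for $I_s$. The induced isomorphisms of Dolbeault cohomology are compatible with cup products.
\item
\label{item-HL}
The map $\bar{\sigma}^{n-i}:H^i(Y,W)\rightarrow H^{2n-i}(Y,W)$ is an isomorphism, for $i\leq n$.
\end{enumerate}
\end{lem}

\begin{proof}
The $Sp(1)$-invariant two-forms at a point form the Lie algebra ${\mathfrak{sp}}(n)$. So the curvature of $W$ is a section of ${\mathfrak{sp}}(n)\otimes\SheafEnd(W)$, and it acts on $W$-valued forms. As $Y$ is Ricci flat, the Weitzenb\"{o}ck formula expresses twice the $\bar{\partial}$-Laplacian on $(0,*)$-forms as $\nabla^*\nabla+R$, where $R$ is a universal multiple of this action. The expression is the same for all $I_s$. It commutes with $Sp(1)$ and with exterior multiplication by $\bar{\sigma}$, since both are parallel and commute with ${\mathfrak{sp}}(n)$.

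The group $Sp(1)$ acts by isometries and preserves exterior products. It thus commutes with harmonic projection, and part (\ref{item-rotation}) follows. Part (\ref{item-HL}) follows because $\bar{\sigma}^{n-i}$ is a pointwise isomorphism from $(0,i)$-forms to $(0,2n-i)$-forms.
\end{proof}

The following is a form of the hyperk\"{a}hler Nahm transform (compare \cite{BJ}).

\begin{lem}
\label{lem-nahm}
Let $P$ and $Y$ be hyperk\"{a}hler manifolds, $\dim_\CC Y=2n$, and let $W$ be a hyperholomorphic bundle on $P\times Y$. Assume that its restrictions $W_p$ satisfy $H^i(Y,W_p)=0$, for all $p\in P$ and all $i\neq n$. Then $\pi_{1*}(ch(W)\pi_2^*td_Y)$ belongs to $A(P)$.
\end{lem}

\begin{proof}
The spaces of harmonic $W_p$-valued $(0,n)$-forms have constant dimension. They form a smooth hermitian bundle $\widehat{W}$ over $P$. The index theorem for families yields
$(-1)^nch(\widehat{W})=\pi_{1*}(ch(W)\pi_2^*td_Y)$.
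Covariant differentiation along $P$, followed by harmonic projection, is a unitary connection $\widehat{\nabla}$ on $\widehat{W}$.

Write the $\bar{\partial}$-operator of $W$ as $\bar{\partial}_P+\bar{\partial}_Y$. The two summands anticommute and have square zero. The $(0,1)$-part of $\widehat{\nabla}$ is the operator induced by $\bar{\partial}_P$ on the $\bar{\partial}_Y$-cohomology, so its square vanishes. As $\widehat{\nabla}$ is unitary, its curvature has type $(1,1)$.

By Lemma \ref{lem-lefschetz}(\ref{item-rotation}), the same construction applies to every $I_s$. The action of $Sp(1)$ on forms along $Y$ commutes with covariant differentiation along $P$. It therefore identifies all the resulting bundles with connection. Hence the curvature of $\widehat{\nabla}$ has type $(1,1)$ for every $I_s$.
\end{proof}

\section{A generic vanishing theorem}
In Subsection \ref{sec-kernels} we recall Markman's Fourier-Mukai kernels. In Subsection \ref{sec-vanishing} we prove the vanishing theorem and deduce that the rings $A(\bullet)$ are preserved by Gysin homomorphisms.

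\subsection{Fourier-Mukai kernels over generic manifolds}
\label{sec-kernels}

\begin{defi}
\label{def-generic}
A manifold $X$ of $K3^{[n]}$-type is {\em generic} if every manifold $Y$ of $K3^{[n]}$-type, such that $H^2(Y,\QQ)$ is Hodge isometric to $H^2(X,\QQ)$, has the following properties.
\begin{enumerate}
\item $Y$ has no proper closed analytic subvariety of positive dimension.
\item Every rational Hodge class on $Y\times Y$ remains of Hodge type under all deformations of $Y$.
\end{enumerate}
\end{defi}

Each of the two properties holds away from a countable union of proper analytic subsets of the moduli space of marked manifolds. For the first this is the main theorem of \cite{V-trianalytic}. The group of rational isometries is countable, and so generic manifolds exist. The second property implies that a generic $X$ has trivial Picard group, and that the Hodge endomorphisms of $H^2(X,\QQ)$ are the rational scalars.

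\begin{thm}
\label{thm-kernel}
{\rm (\cite[Theorems 1.5 and 8.4, Lemma 1.6]{M-isometries}, see also \cite[Sec. 1.4]{MSYZ})}
Let $Y$ be of $K3^{[n]}$-type with trivial Picard group, and let $r\geq 2$. There exist a manifold $Z=Z_r$ of $K3^{[n]}$-type, a Hodge isometry $\psi:H^2(Y,\QQ)\rightarrow H^2(Z,\QQ)$, and a twisted vector bundle $\U$ on $Y\times Z$ with the following properties.
\begin{enumerate}
\item
\label{item-index}
$\psi$ maps K\"{a}hler classes to K\"{a}hler classes. The integral classes with integral image form a subgroup of index $r$ in $H^2(Y,\ZZ)$.
\item
\label{item-path}
$\U$ is obtained from the locally free kernel of a derived equivalence between two projective Hilbert schemes, by deforming it as a slope-stable projectively hyperholomorphic bundle along a chain of twistor lines of the product. The class $\kappa_2(\U)$ remains of Hodge type along the deformations of the pair $(Y,Z)$ for which $\psi$ remains a Hodge isometry.
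\item
\label{item-reversing}
The class $\kappa(\U)\sqrt{td_{Y\times Z}}$ induces an isomorphism $\phi:H^*(Y,\QQ)\rightarrow H^*(Z,\QQ)$, which preserves the Mukai pairing $\int\alpha^\vee\beta$ and maps $H^k(Y,\QQ)$ to $H^{4n-k}(Z,\QQ)$. There is a constant $c\in\QQ^\times$ such that $\Lambda_x=c\,\phi^{-1}L_{\psi(x)}\phi$, for all $x\in H^2(Y,\QQ)$.
\end{enumerate}
\end{thm}

Given $z\in Z$, let $\U_z$ be the restriction of $\U$ to $Y\times\{z\}$. A tangent vector $\xi\in T_zZ$ determines a Kodaira-Spencer class $k(\xi)\in H^1(Y,\SheafEnd(\U_z))$.

\begin{lem}
\label{lem-partners}
Let $Y$ be generic, with a chosen hyperk\"{a}hler structure.
\begin{enumerate}
\item
\label{item-distinct}
The manifolds $Z_r$, $r\geq 2$, are generic and pairwise non-isomorphic.
\item
Each $Z=Z_r$ has a hyperk\"{a}hler structure for which $\U$ is projectively hyperholomorphic.
\item
\label{item-KS}
For every $z\in Z$, the class $\bar{\sigma}\cdot id\in H^2(Y,\SheafEnd(\U_z))$ is a sum of products $k(\xi)k(\xi')$.
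\end{enumerate}
\end{lem}

\begin{proof}
(1) Genericity is clear from the definition. The only Hodge isometries from $H^2(Y,\QQ)$ to $H^2(Z_r,\QQ)$ are $\pm\psi$. Hence the isomorphism class of $Z_r$ determines $r$, by Theorem \ref{thm-kernel}(\ref{item-index}).

(2) Take the structure whose three K\"{a}hler classes are the images under $\psi$ of those of $Y$. Then $\kappa_2(\U)$ has type $(2,2)$ for every $I_s$. The bundle $\U$ is stable for some K\"{a}hler class, hence for all, since $Y\times Z$ has trivial Picard group.

(3) Suppose first that $\U$ is the kernel of a derived equivalence of projective manifolds. The equivalence induces an isomorphism of algebras
\[
\wedge^*T_zZ=\Ext^*(\OO_z,\OO_z)\longrightarrow H^*(Y,\SheafEnd(\U_z)),
\]
which is the Kodaira-Spencer map in degree one. So the statement holds in this case. By Theorem \ref{thm-kernel}(\ref{item-path}), it remains to show that it is preserved along a twistor line.

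Let $F$ be the curvature of $\U$. For $\xi$ of type $(1,0)$, the class $k(\xi)$ is represented, up to sign, by the restriction of the contraction $\iota_\xi F$ to $Y\times\{z\}$. An element $\gamma\in Sp(1)$ maps $\iota_\xi F$ to $\iota_{\gamma\xi}F$, since $F$ is invariant. Hence the algebra isomorphism of Lemma \ref{lem-lefschetz}(\ref{item-rotation}), for the bundle $\SheafEnd(\U_z)$, maps Kodaira-Spencer classes to Kodaira-Spencer classes. It maps $\bar{\sigma}\cdot id$ to a non-zero multiple of the corresponding class for $I_s$.
\end{proof}

\subsection{Vanishing and Gysin homomorphisms}
\label{sec-vanishing}
Keep the notation of Lemma \ref{lem-partners}. Fix $z_0\in Z$ and set
\[
Q_z \ := \ \U_z\otimes\U_{z_0}^*.
\]
The cocycles of roots of unity which twist $\U_z$ and $\U_{z_0}$ are cohomologous, as $Z$ is connected. So $Q_z$ is an untwisted hyperholomorphic bundle on $Y$. It is well defined up to isomorphism, since $Y$ is simply connected. For the same reasons the bundles $Q_z$ form a holomorphic bundle over $Y\times B$, for every ball $B\subset Z$. Note that $ch(Q_z)$ does not depend on $z$.

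\begin{thm}
\label{thm-GV}
Let $W$ be a hyperholomorphic bundle on $Y$. Then
\[
H^i(Y,W\otimes Q_z)=0,\qquad i\neq n,
\]
for all but finitely many $z\in Z$.
\end{thm}

\begin{proof}
The set of $z$ for which the vanishing fails is closed and analytic, by semi-continuity. As $Z$ is generic, it suffices to find one point outside this set.

Choose a ball $B\subset Z$ over which all the dimensions $h^i(Y,W\otimes Q_z)$ are constant, and let $z\in B$. The higher direct images over $B$ are locally free and commute with base change. Hence every class in $H^i(Y,W\otimes Q_z)$ extends to first order in every direction $\xi\in T_zZ$. The obstruction to such an extension is the cup product with $k(\xi)$, acting through the factor $\U_z$. So all the classes $k(\xi)$ act as zero on $H^*(Y,W\otimes Q_z)$. By Lemma \ref{lem-partners}(\ref{item-KS}), $\bar{\sigma}$ acts as zero as well. Lemma \ref{lem-lefschetz}(\ref{item-HL}) now shows that $H^i$ and $H^{2n-i}$ vanish for $i<n$.
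\end{proof}

The next lemma will let us choose $z$ uniformly when $W$ varies in a family.

\begin{lem}
\label{lem-orthogonal}
Let $Y_1,\dots,Y_m$, and $Z$ be generic, and set $P:=Y_1\times\cdots\times Y_m$. Let $\Sigma\subset P\times Z$ be a closed analytic subset with finite fibers over $P$. If $\Sigma$ surjects onto $Z$, then $Z$ is isomorphic to one of the $Y_j$.
\end{lem}

\begin{proof}
Replace $\Sigma$ by an irreducible subvariety of minimal dimension among those which surject onto $Z$. Its image in $P$ has positive dimension. So some projection $\Sigma\rightarrow Y_j$ is non-constant, hence surjective. By minimality, no component of a fiber of this projection surjects onto $Z$. Each such component is therefore mapped to a point of $Z$.

It follows that the image $C$ of $\Sigma$ in $Y_j\times Z$ is irreducible, and is finite and surjective over $Y_j$. So $\dim C=2n$. Since $C$ surjects onto $Z$, it does not contain $Y_j\times\{z\}$ for any $z$. Hence $C$ is finite over $Z$ as well. Neither $Y_j$ nor $Z$ contains a divisor. By purity of the branch locus, the normalization of $C$ is \'{e}tale over both. Both are simply connected, and so $Y_j\cong Z$.
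\end{proof}

\begin{thm}
\label{thm-gysin}
Let $Y_1,\dots,Y_m$, and $Y$ be generic, with chosen hyperk\"{a}hler structures, and set $P:=Y_1\times\cdots\times Y_m$. The Gysin homomorphism of the projection $\pi:P\times Y\rightarrow P$ maps $A(P\times Y)$ into $A(P)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem-partners}(\ref{item-distinct}), we can choose $r$ so that the manifold $Z=Z_r$ associated to $Y$ is not isomorphic to any $Y_j$. Let $\epsilon$ be the pullback of $ch(Q_z)td_Y$ to $P\times Y$. It is a unit of the ring $A(P\times Y)$, since its constant term is non-zero.

Let $W$ be a hyperholomorphic bundle on $P\times Y$. Set
\[
\Sigma:=\{(p,z)\in P\times Z \ : \ H^i(Y,W_p\otimes Q_z)\neq 0 \mbox{ for some } i\neq n\}.
\]
This is a closed analytic subset, and its fibers over $P$ are finite by Theorem \ref{thm-GV}. By Lemma \ref{lem-orthogonal}, there is a point $z\in Z$ outside its image. Apply Lemma \ref{lem-nahm} to the tensor product of $W$ with the pullback of $Q_z$. We get that $\pi_*(ch(W)\epsilon)$ belongs to $A(P)$. The unit $\epsilon$ does not depend on $W$, and so the classes $ch(W)\epsilon$ span $A(P\times Y)$.
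\end{proof}

\section{Monodromy invariant classes}
\label{sec-invariant}
In Subsection \ref{sec-generators} we list generators for the ring of invariant classes. In Subsection \ref{sec-one-class} we express them in terms of a single class on $X$ and the Lefschetz operators.

\subsection{Generators}
\label{sec-generators}
Fix a projective $K3$ surface $S$ containing two disjoint smooth rational curves, for example a projective Kummer surface. Endow $\widetilde{V}:=K_{top}(S)\otimes\QQ$ with the Mukai pairing $(x,y):=-\chi(x^\vee\otimes y)$. Let $v$ be the class of the ideal sheaf of $n$ points, and let ${\mathcal I}$ be the universal ideal sheaf on $S\times S^{[n]}$. For $x\in\widetilde{V}$ set
\[
e_x:=-\pi_{2!}\left(\pi_1^!x^\vee\otimes[{\mathcal I}]\right),\qquad
u(x):=ch(e_x)\exp(-\lambda),\qquad \lambda:=\frac{c_1(e_v)}{2n-2}.
\]
Denote by $u_i(x)$ the summand of $u(x)$ of degree $2i$. Let $\Gamma$ be the group of isometries of $K_{top}(S)$ which fix $v$ and preserve the orientation of the positive cone. We need the following results of Markman.
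\begin{enumerate}
\item[(a)] The map $u_1$ restricts to an isometry from $v^\perp$ onto $V:=H^2(S^{[n]},\QQ)$. We use it to write $\widetilde{V}=\QQ v\oplus V$.
\item[(b)] There is a surjective homomorphism $\Gamma\rightarrow\ker(\rho)$ with respect to which $u$ is equivariant. Every monodromy operator maps $u(v)$ to $u(v)$ or to $u(v)^\vee$.
\item[(c)] The classes $u_i(x)$ generate the ring $H^*(S^{[n]},\QQ)$.
\end{enumerate}
For (a) and (b) see \cite[Sec. 3 and 8]{M}. Statement (c) follows from (a) and the fact that the K\"{u}nneth factors of $ch({\mathcal I})$ generate the cohomology ring \cite{M-generators}.

Given any $X$ of $K3^{[n]}$-type, we choose a parallel transport operator from $S^{[n]}$ to $X$ and regard $u$ as a map to $H^*(X,\QQ)$. Set
\[
\beta_{il}:=\sum_a u_i(x^a)\otimes u_l(x_a)\ \in \ H^{2i}(X,\QQ)\otimes H^{2l}(X,\QQ).
\]

\begin{prop}
\label{prop-generators}
The action of $\Gamma$ on $H^*(X^d,\QQ)$ extends to an algebraic action of $O(V)$ by graded ring automorphisms. The ring of invariant classes is generated by the classes $\pi_j^*u_i(v)$ and $(\pi_j,\pi_k)^*\beta_{il}$, where $1\leq j,k\leq d$ and $1\leq i,l\leq 2n$.
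\end{prop}

\begin{proof}
Let $R_d$ be the symmetric algebra of the graded vector space which consists of $d$ copies of $\widetilde{V}$ in each of the degrees $2,4,\dots,4n$. By (b) and (c), the maps $\pi_j^*u_i$ define a $\Gamma$-equivariant surjection
\begin{equation}
\label{eq-R}
R_d\longrightarrow H^*(X^d,\QQ).
\end{equation}
The group $\Gamma$ is an arithmetic subgroup of $O(V)$, and it contains the reflections in classes of square $-2$. So it is Zariski dense in $O(V)$, by Borel's density theorem. The kernel of (\ref{eq-R}) is thus $O(V)$-stable, which proves the first statement. As $O(V)$ is reductive, (\ref{eq-R}) is surjective on invariants. By the first fundamental theorem of invariant theory, the invariants of $R_d$ are generated by the copies of $v$ and by the tensors $\sum_a x^a\otimes x_a$ formed from two, possibly equal, copies of $V$.
\end{proof}

\subsection{Reduction to the class $u(v)$}
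\label{sec-one-class}
Set $\tilde{u}(x):=u(x)\sqrt{td_X}$. The next result is a cohomological counterpart of the comparison of the Hochschild cohomologies of $S$ and $S^{[n]}$ in \cite{MM}.

\begin{prop}
\label{prop-lefschetz}
There exist $a,b\in\QQ$ such that
\[
\tilde{u}(x)=(aL_x+b\Lambda_x)\,\tilde{u}(v),\qquad \mbox{for all } x\in V.
\]
\end{prop}

\begin{proof}
The statement is preserved by parallel transport, so we may assume that $X=S^{[n]}$. Consider the Lie algebra
\[
{\mathfrak h}:=\{(\xi,\eta)\in\so(\widetilde{V})\oplus{\mathfrak g} \ : \ \tilde{u}\circ\xi=\eta\circ\tilde{u}\}.
\]
It contains the diagonal copy of $\so(V)$, since $\tilde{u}$ is $O(V)$-equivariant.

We claim that ${\mathfrak h}$ contains a pair $(\xi,\eta)$ with $\xi(v)\neq 0$. Let $C_1$ and $C_2$ be disjoint smooth rational curves in $S$ and set $\LB:=\OO_S(C_1-C_2)$. Neither $\LB$ nor $\LB^{-1}$ has a non-zero section, and $\chi(\LB)=0$. So both have vanishing cohomology. The spherical twist $\Phi$ associated to $\LB$ thus satisfies $\Phi(\OO_S)\cong\OO_S$. It acts on $\widetilde{V}$ as the reflection in $[\LB]$, and it preserves Euler characteristics.

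For $E\in D^b(S)$, let $E^{[n]}$ be its image under the integral transform whose kernel is the structure sheaf of the universal subscheme. By \cite[Theorem 1.1 and Sec. 3]{krug}, there is an equivalence $\Psi:D^b_{{\mathfrak S}_n}(S^n)\rightarrow D^b(S^{[n]})$ satisfying $\Psi(\OO_{S^n})\cong\OO_{S^{[n]}}$ and, functorially in $E$,
\[
\Psi\left({\rm Ind}_{{\mathfrak S}_{n-1}}^{{\mathfrak S}_n}(E\boxtimes\OO_S\boxtimes\cdots\boxtimes\OO_S)\right)\cong E^{[n]}.
\]
The $n$-th exterior tensor power of the kernel of $\Phi$ defines an auto-equivalence of $D^b_{{\mathfrak S}_n}(S^n)$ \cite{ploog}. Let $\widetilde{\Phi}$ be its conjugate by $\Psi$. Since $\Phi$ fixes $\OO_S$, we get
\[
\widetilde{\Phi}(\OO_{S^{[n]}})\cong\OO_{S^{[n]}},\qquad
\widetilde{\Phi}\circ(\bullet)^{[n]}\cong(\bullet)^{[n]}\circ\Phi.
\]
The kernels of isomorphic integral transforms have isomorphic cohomology sheaves \cite[Theorem 1.2]{CS}. So the second identity holds in rational topological $K$-theory as well. Now $e_{y^\vee}=y^{[n]}-\chi(y)[\OO_{S^{[n]}}]$. We conclude that
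\[
\tilde{u}\circ s=\gamma\circ\tilde{u},\qquad \gamma:=\exp(-L_\lambda)\circ\widetilde{\Phi}^H\circ\exp(L_\lambda),
\]
where $s$ is the reflection in $[\LB^{-1}]$ and $\widetilde{\Phi}^H$ is the action of $\widetilde{\Phi}$ on Mukai vectors.

The action of a derived equivalence normalizes ${\mathfrak g}$, by Taelman's theorem \cite[Theorem A]{taelman}. Hence so does $\gamma$, and ${\mathfrak h}$ is stable under conjugation by $(s,\gamma)$. The projection of ${\mathfrak h}$ to $\so(\widetilde{V})$ therefore contains $\so(s(v)^\perp)$. The class $s(v)=v+n[\LB^{-1}]$ is not proportional to $v$. So $\so(s(v)^\perp)$ does not annihilate $v$, and the claim is proved.

The map ${\mathfrak h}\rightarrow V$ sending $(\xi,\eta)$ to $\xi(v)$ is thus a non-zero homomorphism of $\so(V)$-modules. It admits an equivariant section $x\mapsto(\xi_x,\eta_x)$. By (\ref{eq-LLV}) and Schur's Lemma, $\eta_x=aL_x+b\Lambda_x$ for constants $a$ and $b$. Finally, $\tilde{u}(x)=\tilde{u}(\xi_x(v))=\eta_x\tilde{u}(v)$.
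\end{proof}

\section{A stable vector bundle of rank $4n-4$}
The class $u(v)$ comes from a complex which is singular at one point. We remove the singularities by deforming the direct sum of two such complexes.

\begin{prop}
\label{prop-G}
Let $X$ and $\omega$ be as in Theorem \ref{thm-main}. There is a projectively hyperholomorphic twisted vector bundle $G$ of rank $4n-4$ on $(X,\omega)$, such that $\kappa(G)$ is equal to $2u(v)$ or to $2u(v)^\vee$.
\end{prop}

In particular $q^{-1}=c_2(TX)+\kappa_2(G)$ in $H^4(X,\QQ)$, by \cite[Lemma 1.5]{M}. The proof uses the following standard criterion twice.

\begin{lem}
\label{lem-stable}
Let $E_1$ and $E_2$ be non-isomorphic Gieseker-stable torsion free sheaves on a polarized projective manifold, with the same reduced Hilbert polynomial. Let $\{E_t\}$ be a flat family over a small disc, with central fiber $E_0=E_1\oplus E_2$. Assume that its Kodaira-Spencer class has non-zero components in both $\Ext^1(E_1,E_2)$ and $\Ext^1(E_2,E_1)$. Then $E_t$ is stable for all sufficiently small $t\neq 0$.
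\end{lem}

\begin{proof}
The sheaves $E_t$ are semistable for small $t$. Consider the relative Quot space of quotients of $E_t$ of intermediate rank with the same reduced Hilbert polynomial. It is proper over the disc, and its central fiber consists of the two projections of $E_0$. Its tangent space at the projection onto $E_2$ is an extension, by $\Hom(E_1,E_2)$, of the kernel of the map $\CC\rightarrow\Ext^1(E_1,E_2)$ given by the Kodaira-Spencer class. So this tangent space vanishes, and so does the other one. Both points are thus isolated in the Quot space. By properness, the fibers over small $t\neq 0$ are empty.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-G}]
By \cite[Sec. 7.1]{M}, there is a projective moduli space $M$ of stable sheaves of positive rank on a $K3$ surface $S'$, such that $M$ is of $K3^{[n]}$-type and the universal sheaf ${\mathcal E}$ is twisted by a Brauer class $\theta$ of order $2n-2$ on $M$. The rank of every $\theta$-twisted sheaf is then divisible by $2n-2$. Given a sheaf $E$ on $S'$, set
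\[
\Theta(E):=R\pi_{2*}R\SheafHom(\pi_1^*E,{\mathcal E})[1].
\]
Locally on $M$, this is a complex of vector bundles in degrees $-1$, $0$, and $1$. Its derived fiber at the point of $M$ representing a sheaf $E'$ is $R\Hom(E,E')[1]$.

Choose distinct points $m_1,m_2\in M$, representing sheaves $E_1$ and $E_2$. The class $\kappa(\Theta(E_j))$ is a parallel transport of $u(v)$ or of $u(v)^\vee$ \cite[Sec. 3.2 and 5]{M}.

\medskip
\noindent
{\em Step 1. The sheaves $F_j$.}
Away from $m_j$, the complex $\Theta(E_j)$ is a vector bundle of rank $2n-2$ in degree $0$. Let $F_j$ be its cohomology sheaf in degree $0$. The cohomology sheaf in degree $-1$ vanishes, and the one in degree $1$ is non-zero and supported at $m_j$. The local cohomology $H^i_{m_j}(\Theta(E_j))$ vanishes for $i<2n-1$, and so for $i\leq 2$. The long exact sequence of local cohomology now shows that $F_j$ has depth exactly $2$ at $m_j$. So $F_j$ is reflexive and is not locally free at $m_j$. In particular, $F_1$ and $F_2$ are not isomorphic.

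The sheaf $F_j$ has no subsheaf of intermediate rank. Hence it is simple and slope-stable, and $\SheafEnd(F_j)$ is slope-polystable by \cite[Prop. 6.6]{M}. A non-zero homomorphism between $F_1$ and $F_2$ would be injective. Its determinant would be a non-zero section of a line bundle with trivial first Chern class, and so it would be an isomorphism. Thus $\Hom(F_1,F_2)=\Hom(F_2,F_1)=0$.

For $j\neq k$ set $K_{jk}:=R\SheafHom(\Theta(E_j),\Theta(E_k))$. Since $m_1\neq m_2$, this too is locally a complex of vector bundles in degrees $-1$, $0$, and $1$. Removing $m_1$ and $m_2$ thus does not change $H^0(M,K_{jk})$, and so this group is $\Hom(F_j,F_k)=0$. The map
\begin{equation}
\label{eq-injective}
\Theta:\Ext^1(E_k,E_j)\longrightarrow H^1(M,K_{jk})
\end{equation}
is injective. Indeed, on the derived fibers at $m_j$, the morphism $\Theta(e)$ sends the identity of $E_j$ to $\pm e$.

\medskip
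\noindent
{\em Step 2. Restriction to a curve.}
Fix an ample line bundle $\OO(1)$ on $M$. Let $K$ be one of the four objects $K_{12}$, $K_{21}$, $\SheafEnd(F_1)$, $\SheafEnd(F_2)$. Then $H^0(K(-m))$ and $H^1(K(-m))$ vanish for $m\gg 0$. For the reflexive sheaves this is the lemma of Enriques-Severi-Zariski. For $K_{jk}$ it follows from Serre duality and Serre vanishing, since the dual complex has no cohomology sheaves in degrees above $1$, and $2n-1>1$. The restriction of $K$ to a hypersurface avoiding $m_1$ and $m_2$ is a vector bundle. So the same vanishing holds on every smooth subvariety of dimension at least $2$ of such a hypersurface.

Cut $M$ successively by general hypersurfaces of sufficiently large degrees. We obtain a smooth curve $C$, avoiding $m_1$ and $m_2$, such that restriction to $C$ is bijective on $H^0(M,K)$ and injective on $H^1(M,K)$, for all four objects $K$. By the Mehta-Ramanathan theorem \cite[Theorem 7.2.8]{HL}, we may also assume that $\SheafEnd(F_j)|_C$ is polystable, for $j=1,2$.

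Trivialize $\theta$ on $C$, and let $B_j$ be the vector bundle $F_j|_C$. The bundles $B_1$ and $B_2$ are simple, are not isomorphic, and have the same rank and degree. We claim that they are stable. Suppose that $B'\subset B_j$ is a non-zero proper subbundle, whose slope is at least that of $B_j$. Then $\SheafHom(B_j,B')$ is a subbundle of non-negative degree of the polystable bundle $\SheafEnd(B_j)$. So it is polystable of degree zero, and its surjection onto $\SheafEnd(B')$ splits. The identity of $B'$ then lifts to a retraction of $B_j$ onto $B'$. This contradicts the simplicity of $B_j$.

\medskip
\noindent
{\em Step 3. Deformation of $E_0:=E_1\oplus E_2$.}
The Kuranishi space of $E_0$ is the zero locus, in a neighborhood of $0\in\Ext^1(E_0,E_0)$, of a map $f$ to the traceless part of $\Ext^2(E_0,E_0)$. The map $f$ has no linear term, and its quadratic term is a non-zero multiple of the Yoneda square \cite[Sec. 3]{KLS}. Here the target is one-dimensional, and the quadratic term is the Serre duality pairing of the components $e\in\Ext^1(E_1,E_2)$ and $e'\in\Ext^1(E_2,E_1)$.

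These two spaces have dimension $2n-2\geq 2$. So we can choose non-zero $e$ and $e'$ which pair to zero. Then $y_0:=e+e'$ is a smooth point of the quadric. The implicit function theorem, applied to $f(ty)/t^2$ at $(t,y)=(0,y_0)$, yields a family $\{E_t\}$ over a disc with Kodaira-Spencer class $y_0$.

For small $t\neq 0$ the sheaf $E_t$ is stable, by Lemma \ref{lem-stable}. It has the same reduced Hilbert polynomial as the sheaves $E'$ parametrized by $M$, and twice their rank. Hence $\Hom(E_t,E')$ and $\Ext^2(E_t,E')\cong\Hom(E',E_t)^*$ vanish for all such $E'$. So $G_t:=\Theta(E_t)$ is a twisted vector bundle of rank $4n-4$ on $M$. As $E_t$ deforms to $E_1\oplus E_1$, we have $\kappa(G_t)=2\kappa(\Theta(E_1))$.

\medskip
\noindent
{\em Step 4. Stability.}
The restrictions $\Theta(E_t)|_C$ form a family of vector bundles with central fiber $B_1\oplus B_2$. The off-diagonal components of its Kodaira-Spencer class are, up to sign, the restrictions of $\Theta(e)$ and $\Theta(e')$. They are non-zero, by (\ref{eq-injective}) and Step 2. Lemma \ref{lem-stable} shows that $G_t|_C$ is stable for small $t\neq 0$. Fix such a $t$. By openness of stability, the restriction of $G_t$ to a general complete intersection curve of the same multidegree is stable. Hence $G_t$ is slope-stable with respect to $\OO(1)$.

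The class $\kappa_2(G_t)$ is invariant, and so it remains of Hodge type under all deformations. Lemma \ref{lem-deform} deforms $G_t$ to the desired bundle $G$ on $X$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}
\label{sec-proof}
Assume first that $X$ is generic, and fix a hyperk\"{a}hler structure on it. By Lemma \ref{lem-A} and Theorem \ref{thm-gysin}, the rings $A(\bullet)$ of products of generic manifolds are preserved by pullback to a larger product and by integration over a factor. We use this without further comment.

By Proposition \ref{prop-G}, the ring $A(X)$ contains $u(v)$ or $u(v)^\vee$. It is graded, and so it contains all the classes $u_i(v)$, as well as $\tilde{u}(v)$. We show next that $\beta_{il}$ belongs to $A(X\times X)$. Given a linear map $f:V\rightarrow H^*(Y,\QQ)$, set
\[
[f]:=\sum_a x^a\otimes f(x_a)\ \in \ H^*(X\times Y,\QQ).
\]

Apply Theorem \ref{thm-kernel} and Lemma \ref{lem-partners} with $Y=X$. The class $w:=\kappa(\U)\sqrt{td_{X\times Z}}$ belongs to $A(X\times Z)$. The map $\phi$ reverses degrees, so it commutes with $\alpha\mapsto\alpha^\vee$. It therefore preserves the Poincar\'{e} pairing, and $\phi^{-1}$ is induced by the transpose of $w$. Reversal of degrees also means that $w$ lies in $\bigoplus_k H^k(X,\QQ)\otimes H^k(Z,\QQ)$. So the summand of $w$ of degree $4$ is a non-zero Hodge class in $H^2(X,\QQ)\otimes H^2(Z,\QQ)$. As $X$ is generic, it is a multiple of $[\psi]$. Hence $[\psi]$ belongs to $A(X\times Z)$.

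Multiply the two pullbacks of $[\psi]$ to $X\times X\times Z$ by $\tau_Z$, and integrate over $Z$. By (\ref{eq-tau}), the result is $[id_V]=q^{-1}$. So this class belongs to $A(X\times X)$. Consequently, so do the two classes
\begin{eqnarray*}
{[x\mapsto L_x\tilde{u}(v)]} & = & [id_V]\cup\pi_2^*\tilde{u}(v),
\\
{[x\mapsto \Lambda_x\tilde{u}(v)]} & = & c\,(id\otimes\phi^{-1})\left([\psi]\cup\pi_2^*\phi(\tilde{u}(v))\right).
\end{eqnarray*}
Proposition \ref{prop-lefschetz} now shows that $[\tilde{u}|_V]$ belongs to $A(X\times X)$. Dividing by $\pi_2^*\sqrt{td_X}$ and taking graded summands, we see that each $[u_i|_V]$ does. Finally, by (\ref{eq-tau}), the class $\beta_{il}$ is the integral over the first factor of $X^3$ of
\[
\pi_1^*\tau_X\cup(\pi_1,\pi_2)^*[u_i|_V]\cup(\pi_1,\pi_3)^*[u_l|_V].
\]
So $\beta_{il}$ belongs to $A(X\times X)$. By Proposition \ref{prop-generators}, $A(X\times X)$ contains all invariant classes.

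Now let $X'$ be any manifold of $K3^{[n]}$-type, with the hyperk\"{a}hler structure given by a K\"{a}hler class as in the theorem. The space $A(X\times X)$ is spanned by the Chern characters of slope-stable bundles. Their first Chern classes vanish, and their second Chern classes remain of Hodge type under all deformations, by Definition \ref{def-generic}. By Lemma \ref{lem-deform}, parallel transport along a suitable chain of twistor lines maps $A(X\times X)$ into $A(X'\times X')$. It maps the invariant classes onto the invariant classes. So $A(X'\times X')$ contains all invariant classes.

By Proposition \ref{prop-generators}, every invariant class on $(X')^d$ is a polynomial in pullbacks of invariant classes on $X'\times X'$. It thus belongs to $A((X')^d)$, by Lemma \ref{lem-A}. Clearing denominators and collecting the terms with positive and with negative coefficients, we obtain the bundles $W_+$ and $W_-$.
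\hfill $\Box$

\section{Proof of Corollary \ref{cor-hodge}}
\label{sec-hodge}
Set $N:=H^{1,1}(X,\QQ)$, so that $V=N\oplus T$. The subgroup $O(T)$ of $O(V)$ acts on $H^*(X^d,\QQ)$, by Proposition \ref{prop-generators}. The Hodge structure of $H^*(X^d,\QQ)$ is induced by that of $V$ through this action (Section \ref{sec-notation}). So the Hodge classes are the $SO(T)$-invariants. Each is the sum of an $O(T)$-invariant class and a class on which $O(T)$ acts by the determinant character.

We claim that the determinant character does not occur in $H^{2k}(X^d,\QQ)$ if (\ref{eq-range}) holds. By the first fundamental theorem for $SO(T)$, an element of $R_d$ which transforms by this character lies in the ideal generated by the determinants formed from $t$ distinct copies of $T$. There are at most $d$ copies of $T$ in each of the degrees $2,4,6,\dots$. So such a determinant has degree at least $2\sum_{j=1}^t\lceil j/d\rceil$. By (\ref{eq-R}), the character does not occur in $H^*(X^d,\QQ)$ below this degree. The Poincar\'{e} pairing is invariant under $\Gamma$, hence under $O(V)$. So the character has the same multiplicity in degrees $2k$ and $4nd-2k$, and the claim follows.

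If $t=23$, then the $O(T)$-invariant classes are invariant, and Theorem \ref{thm-main} applies. For $d=1$ the left hand side of (\ref{eq-range}) is at most $n$, and the right hand side is $276$.

In general, the proof of Proposition \ref{prop-generators} shows that the ring of $O(T)$-invariants is generated by the invariant classes and by the classes $\pi_j^*u_i(y)$, $y\in N$. We have
\[
u_i(y)=\pi_{2*}\left(\pi_1^*(y\tau_X)\cup\beta_{1i}\right).
\]
The class $\pi_1^*(y\tau_X\,td_X^{-1})\cup\beta_{1i}$ is a vector bundle class, by Theorem \ref{thm-main} and the Lefschetz theorem on $(1,1)$-classes. Hence $u_i(y)$ is analytic, by Grothendieck-Riemann-Roch \cite{OTT}.
\hfill $\Box$

\begin{rem}
\label{rem-det}
Assume that the Hodge group of $V$ is $SO(V)$, and let $\delta$ be a generator of $\wedge^{23}V\subset H^{46}(X^{23},\QQ)$. If $\delta$ is a rational combination of Chern characters of coherent sheaves, then so is every Hodge class on every power of $X$.

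Indeed, by Theorem \ref{thm-main} it suffices to treat a class $\alpha$ on $X^d$ which transforms by the determinant character. Set $\delta':=\delta\cup\prod_j\pi_j^*\tau_X$. The class $\delta'\otimes\alpha$ on $X^{23}\times X^d$ is invariant, and so it is a vector bundle class. Multiply it by the pullback of $\delta$ and integrate over $X^{23}$. The result is a non-zero multiple of $\alpha$, by (\ref{eq-tau}), and the assertion follows from Grothendieck-Riemann-Roch.
\end{rem}

\end{document}
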